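\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,setspace}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[top=3cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\dv}{div}
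\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}

\title[Zilber--Pink for mixed Tate motives]{The Zilber--Pink conjecture for one-parameter families of mixed Tate motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G55, 11G50, 14D07, 19F27}
\keywords{Unlikely intersections, mixed Tate motive, polylogarithm, multiplicative dependence, height}

\begin{document}

\begin{abstract}
We prove the motivic form of the Zilber--Pink conjecture for families of mixed Tate motives over a curve defined over a number field: the dimension of the motivic Galois group drops by two or more at only finitely many algebraic points. In particular, outside a finite set, specializing motivic multiple polylogarithms of weight at least two creates no new linear relations modulo products. It follows that only finitely many algebraic numbers carry a motivic polylogarithm ladder of given weight and bounded index.
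\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

Let $x_1,\dots,x_n$ be multiplicatively independent rational functions on a curve over $\Qbar$, not all constant. Their values become multiplicatively dependent at infinitely many points. Bombieri, Masser and Zannier \cite{BMZ} showed that two independent relations occur only finitely often if the $x_j$ are independent modulo constants, and Maurin removed this extra hypothesis.

\begin{theorem}[\cite{Maurin}, Th\'eor\`eme 1.2]\label{thmMaurin}
An irreducible curve in $\Gm^n$, defined over $\Qbar$ and not contained in a proper algebraic subgroup, has finite intersection with the union of the algebraic subgroups of codimension $2$.
\end{theorem}

This is a case of the Zilber--Pink conjecture, which is now known for curves in semiabelian varieties over $\Qbar$ \cite{BKS}. A proof for all subvarieties of abelian varieties over $\Qbar$ has recently appeared in \cite{OpenAI}.

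Klingler \cite{Klingler} extended the conjecture to variations of mixed Hodge structure. With atypicality measured as in \cite{BKU}, it predicts that a non-constant variation on a curve has only finitely many fibres whose Mumford--Tate domain has codimension at least $2$ in the generic one. For families of motives one can put motivic Galois groups in place of Mumford--Tate groups, and we call this the motivic form of the conjecture. The general results of \cite{BKU,BU} concern loci of positive dimension. Isolated points have been treated for the torsion locus of a fixed normal function; see \cite{GZ,KT}.

In this paper we consider mixed Tate motives, that is, iterated extensions of the motives $\Q(k)$. Extensions of $\Q(0)$ by $\Q(1)^n$ are parametrized by $\Gm^n$, and for them the conjecture is Theorem \ref{thmMaurin}. Longer extensions bring in multiple polylogarithms, and the unlikely intersections are sporadic identities such as Landen's
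$$
\Li_2\Big(\frac{3-\sqrt5}{2}\Big)=\frac{\pi^2}{15}-\log^2\Big(\frac{1+\sqrt5}{2}\Big).
$$
Many more are provided by Lewin's ladders \cite{Lewin}, which are linear relations among $\Li_k(y),\Li_k(y^2),\dots,\Li_k(y^J)$ and $\zeta(k)$ modulo products, for an algebraic number $y$. Cohen, Lewin and Zagier \cite{CLZ} found one numerically in weight $k=16$. The case of a single dilogarithm was settled by Zagier \cite{Zagier}, using heights of totally real numbers. Such identities are not zeros of a fixed normal function. The extension class that vanishes exists only after a multiplicative relation has been imposed, and that relation varies with the point.

\subsection{Main results and methods}

Let $X$ be a smooth, projective, geometrically irreducible curve over a number field $K\subset\Qbar$, and let $S\subseteq X$ be a non-empty open subset. We write $S(\C)$ for the disjoint union of the Riemann surfaces obtained from $S$ through all the embeddings $K\to\C$, and $\tS$ for the disjoint union of their universal covers. A point $s\in S(\Qbar)$ has $[K(s):\Q]$ \emph{conjugates} in $S(\C)$, one for each embedding $K(s)\to\C$. Every component of $S(\C)$ contains some of them.

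Let $\fu=\bigoplus_{k\geq1}\fu_k$ be a finite-dimensional graded Lie algebra over $\Q$, let $U$ be the corresponding unipotent group, and set
$$
\Gamma=\exp\Big(\bigoplus_k(2\pi i)^k\fu_k\Big)\subset U(\C).
$$
A \emph{$U$-variation} on $S$ consists of an element $u\in\fu_1\otimes\cO(S)^*$ and a holomorphic map $P:\tS\to U(\C)$ such that
\begin{enumerate}
\item $dP\cdot P^{-1}=du/u$;
\item the component of degree one of $\log P$ is sent to $u$ by $\exp:\fu_1\otimes\C\to\fu_1\otimes\C^*$;
\item every deck transformation multiplies $P$ on the right by an element of $\Gamma$.
\end{enumerate}
This is the usual description by period matrices of admissible variations of mixed Tate Hodge structure with constant graded pieces (see \cite{BD} and Section \ref{secmot}). There is one variation for each embedding of $K$, and we only require them to share the same $u$.

For a graded Lie subalgebra $\fh\subseteq\fu$ with group $H$, we let $S_\fh$ be the set of $s\in S(\Qbar)$ such that $P$ takes values in $H(\C)\Gamma$ above every conjugate of $s$. The variation is \emph{generic} if $P(\tS)\not\subseteq H(\C)\Gamma$ whenever $\fh\neq\fu$. Our first result is the following.

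\begin{theorem}\label{mainthm}
For a generic $U$-variation on $S$, the union of the sets $S_\fh$, taken over all graded Lie subalgebras $\fh\subset\fu$ of codimension at least $2$, is finite.
\end{theorem}

For $\fu=\fu_1$ this is Theorem \ref{thmMaurin}, which we use in the proof. The number $2$ is optimal as soon as $u$ is not constant.

We now turn to motives. Mixed Tate motives over a number field form a Tannakian category with a canonical fibre functor, given by the weight-graded pieces \cite{DG}. Let $V=\bigoplus V_j$ be a finite-dimensional graded $\Q$-vector space, with $V_j$ in weight $-2j$. Let $\fn$ be the graded Lie algebra of endomorphisms of $V$ that raise $j$, and let $N$ be its group. By a \emph{family of mixed Tate motives} on $S$ we mean an $N$-variation together with, for each $s\in S(\Qbar)$, a mixed Tate motive $M_s$ over $K(s)$ with graded space $V$, whose Hodge realizations are the fibres of the variation at the conjugates of $s$.

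We write $\fu(s)\subseteq\fn$ for the Lie algebra of the unipotent radical of the motivic Galois group of $M_s$. The \emph{generic Lie algebra} of the family is the smallest graded Lie subalgebra $\fu\subseteq\fn$ to which the variation reduces. It contains every $\fu(s)$.

\begin{theorem}\label{motthm}
Consider a family of mixed Tate motives on $S$ with generic Lie algebra $\fu$. Then, for all but finitely many $s\in S(\Qbar)$, we have
$$
\dim\fu(s)\geq\dim\fu-1\qquad\text{and}\qquad \fu(s)_k=\fu_k\ \text{ for all } k\geq2 .
$$
\end{theorem}

Note that neither the height nor the degree of $s$ is restricted.

To state some consequences, let $\cL=\bigoplus_{k\geq1}\cL_k$ be the Lie coalgebra of mixed Tate motives over $\Qbar$, that is, the space of motivic periods modulo products and $2\pi i$. To $y=(y_0,\dots,y_{k+1})\in\Qbar^{k+2}$, Goncharov \cite{Gon05} attaches the class $I(y)\in\cL_k$ of the iterated integral of $dz/(z-y_1),\dots,dz/(z-y_k)$ from $y_0$ to $y_{k+1}$. These classes include all multiple polylogarithms. For instance $\Li^{\cL}_k(y)=-I(0,1,0,\dots,0,y)$ and $\zeta^{\cL}(k)=\Li^{\cL}_k(1)$.

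\begin{corollary}\label{corint}
Let $k\geq2$ and let $y^{(1)},\dots,y^{(r)}\in\cO(S)^{k+2}$. Suppose that the difference of any two entries of the same tuple is zero or a unit. Then, for all but finitely many $s\in S(\Qbar)$, every $\Q$-linear relation among $I(y^{(1)}(s)),\dots,I(y^{(r)}(s))$ remains true when $s$ is replaced by any point of $S(\Qbar)$.
\end{corollary}

The hypothesis on the differences can always be achieved by shrinking $S$. The conclusion is false for $k=1$.

\begin{corollary}\label{corladder}
Let $k\geq2$ and $J\geq1$. There are only finitely many $y\in\Qbar$ such that
$$
n_1\Li_k^{\cL}(y)+n_2\Li_k^{\cL}(y^2)+\dots+n_J\Li_k^{\cL}(y^J)\in\Q\,\zeta^{\cL}(k)
$$
for some integers $n_1,\dots,n_J$, not all zero.
\end{corollary}

We stress that we do not prove the Hodge-theoretic form of the conjecture, in which only one conjugate of $s$ is assumed to be atypical. For families of motives the two forms agree if the regulator of a single embedding, $K_{2k-1}(\Qbar)\otimes\Q\to\C/(2\pi i)^k\Q$, is injective for all $k$. This is conjectured (see \cite{Ram}) but open.

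Let us describe the proof of Theorem \ref{mainthm}. By Maurin's theorem we may assume that $s$ satisfies just one multiplicative relation $f(s)=1$. The second condition on $s$ then says that an iterated primitive of some $\log g$ with respect to $\log f$ takes a value in $(2\pi i)^k\Q$. Here $f$ and $g$ are monomials in the coordinates of $u$, with unbounded exponents. The monodromy of the primitive forces the tame symbols of $f$ and $g$ to be roots of unity, and this bounds the height of $s$. By Rolle's theorem, $|g|=1$ at all but a bounded number of conjugates of $s$. On the other hand, the tame symbols and the maximum principle prevent $|g|$ from being $1$ on the whole curve $|f|=1$, even after passing to a limit with real exponents. So the conjugates of $s$ essentially avoid an arc of that curve. This yields a positive lower bound for the height of the value at $s$ of every monomial close to $f$, which is incompatible with $f(s)=1$.

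\section{Proof of Theorem \ref{mainthm}}

Enlarging $K$ does not change the sets $S_\fh$, so we assume that $\Sigma=X\setminus S$ consists of $K$-rational points. We choose a basis $e_1,\dots,e_n$ of $\fu_1$ such that $u=\sum e_j\otimes x_j$ with $x_j\in\cO(S)^*$. The component of degree one of $\log P$ is $\sum\ell_je_j$, where $\exp(\ell_j)/x_j$ is a root of unity on each component of $\tS$. We identify linear forms on $\fu_1$ with vectors $a\in\Q^n$ and put
$$
x^a=\prod x_j^{a_j}\in\cO(S)^*\otimes\Q,\qquad \ell_a=\sum a_j\ell_j .
$$
The value $x^a(s)$ lies in $\Qbar^*\otimes\Q$, so roots of unity are ignored. The absolute logarithmic Weil height $h$ is a norm on this space. The function $\log|x^a|=\sum a_j\log|x_j|$ on $S(\C)$ makes sense for all $a\in\R^n$. We write $|\cdot|$ also for Euclidean norms. Throughout the section, implied constants depend only on the variation and on the choices made for it.

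A \emph{character of degree $k$} of a graded Lie algebra is a non-zero linear form that vanishes on all commutators and on all graded pieces but the $k$-th. By nilpotency, every proper graded subalgebra lies in the kernel of a character. If $\lambda$ is a character of $\fu$ of degree $k$, then $\lambda\circ\log:U(\C)\to\C$ is a homomorphism that maps $\Gamma$ onto $(2\pi i)^k\Q$. As the variation is generic, we have
\begin{equation}\label{generic}
\lambda(\log P(\tS))\not\subseteq(2\pi i)^k\Q .
\end{equation}
In particular, $x^a\neq1$ for $a\neq0$.

\begin{lemma}\label{lemchar}
Let $s\in S_\fh$, and let $a$ be a character of $\fu$ that vanishes on $\fh$. Then $a$ has degree one, $x^a(s)=1$, and $x^a$ is not constant.
\end{lemma}

\begin{proof}
Let $k$ be the degree of $a$. The function $a(\log P)$ takes values in $(2\pi i)^k\Q$ above the conjugates of $s$, and its differential is $a(du/u)$. If $k\geq2$, it is therefore constant on each component of $\tS$, against \eqref{generic}. So $k=1$ and $x^a(s)=1$. Since $x^a\neq1$, it cannot be constant.
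\end{proof}

By Theorem \ref{thmMaurin}, there are only finitely many $s$ with $x^a(s)=x^b(s)=1$ for two linearly independent $a,b\in\Q^n$. (If all the $x_j$ are constant there are none.) We call $S_0$ the set of the remaining points that lie in some $S_\fh$ with $\fh$ of codimension at least $2$. We have to show that $S_0$ is finite.

\begin{lemma}\label{lemchain}
Let $s\in S_0$. There are linearly independent $a,b\in\Q^n$, with $x^a$ non-constant and $x^a(s)=1$, an integer $k\geq2$ with $\fu_k\neq0$, and holomorphic functions $L_1,\dots,L_k$ on $\tS$ such that
\begin{enumerate}[\rm(i)]
\item $L_1=\ell_b$ and $dL_j=L_{j-1}\,d\ell_a$ for $2\leq j\leq k$;
\item every deck transformation sends $L_1$ to $L_1+\rho_1$ and $L_2$ to $L_2+\rho_2+\rho_1\ell_a$, for some $\rho_j\in(2\pi i)^j\Q$;
\item $L_k$ takes values in $(2\pi i)^k\Q$ above the conjugates of $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
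Let $s\in S_\fh$ with $\fh$ of codimension at least $2$. We choose a character $a$ of $\fu$ with $\fh\subset\fa:=\ker a$, and then a character $c$ of $\fa$ with $\fh\subseteq\ker c$. Lemma \ref{lemchar} applies to $a$. Let $k$ be the degree of $c$. If $k=1$, then $c$ extends to a character of $\fu$ independent of $a$, and Lemma \ref{lemchar} gives a second multiplicative relation at $s$. Hence $k\geq2$.

Choose $e\in\fu_1$ with $a(e)=1$, and let $D$ be the endomorphism of $M=\fa/[\fa,\fa]$ induced by $\ad e$. Each complex point of the group with Lie algebra $\fu/[\fa,\fa]$ can be written uniquely as $(m,t):=\exp(m)\exp(te)$ with $m\in M\otimes\C$ and $t\in\C$, and
\begin{equation}\label{law}
(m,t)(m',t')=(m+\exp(tD)m',\,t+t').
\end{equation}
Elements of $\Gamma$ map to pairs with $m\in\bigoplus(2\pi i)^jM_j$ and $t\in2\pi i\Q$. The image of $P$ has the form $(m,\ell_a)$, and the component of degree one of $m$ is $\sum\ell_je_j-\ell_ae$. By \eqref{law}, the image of $dP\cdot P^{-1}$ is $dm-Dm\,d\ell_a+e\,d\ell_a$. Therefore $dm=Dm\,d\ell_a$ in all degrees greater than one.

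For $1\leq j\leq k$ we put $c_j=c\circ D^{k-j}$, which is a linear form of degree $j$ on $M$, and $L_j=c_j(m)$. We let $b$ be the linear form on $\fu_1$ that equals $c_1$ on $\fa_1=M_1$ and vanishes at $e$. Then (i) holds. By \eqref{law}, a deck transformation that acts through $(m',t')$ sends
\begin{equation}\label{monodromy}
L_j\ \text{ to }\ L_j+\sum_{r=0}^{j-1}\rho_{j-r}\frac{\ell_a^r}{r!},\qquad\text{where }\rho_j=c_j(m')\in(2\pi i)^j\Q .
\end{equation}
This gives (ii). Above a conjugate of $s$ we have $(m,\ell_a)=(m'',0)(m',t')$, where $c(m'')=0$ and $(m',t')$ comes from $\Gamma$. So $L_k=c(m')$ there, which is (iii).

Since $a(e)=1$ and $b(e)=0$, it remains to show that $c_1\neq0$. Otherwise, let $j\geq2$ be minimal with $c_j\neq0$. Then $c_j\circ D=c_{j-1}=0$, so $c_j$ defines a character $\lambda$ of $\fu$ of degree $j$ with $\lambda(\log P)=L_j$. On any component of $\tS$ the function $L_j$ is a constant $\kappa$, by (i). We claim that $\kappa\in(2\pi i)^j\Q$, which contradicts \eqref{generic}.

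If $j=k$, the claim follows from (iii). If $j<k$, consider the deck transformation given by a loop around a zero of $x^a$. It adds a non-zero $t'\in2\pi i\Q$ to $\ell_a$, and so it adds $\kappa t'$ to $L_{j+1}$. We have $\rho_1=\dots=\rho_{j-1}=0$ by the choice of $j$, and then $\rho_j=0$ because $L_j$ is constant. Now \eqref{monodromy} gives $\kappa t'=\rho_{j+1}$, and the claim follows.
\end{proof}

For $z\in\Sigma$ we fix a uniformizer $w_z\in K(X)$. Let $p_z(a)\in\Q$ and $\kappa_z(a)\in K^*\otimes\Q$ be the order and the leading coefficient of $x^a$ at $z$. Both are linear in $a$. We write $\dv a=(p_z(a))_{z\in\Sigma}$ and extend $p_z$ and $\dv$ to $\R^n$.

We call a plane $W\subseteq\Q^n$ \emph{tempered} if $\dv$ is not identically zero on $W$ and
\begin{equation}\label{tame}
\kappa_z(a)^{p_z(b)}=\kappa_z(b)^{p_z(a)}\qquad\text{for all } z\in\Sigma \text{ and } a,b\in W .
\end{equation}
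It suffices to check this for one basis $a,b$ of $W$. The next lemma is the classical computation of the tame symbol as a monodromy; see \cite{Deligne}.

\begin{lemma}\label{lemtame}
The vectors $a,b$ of Lemma \ref{lemchain} span a tempered plane.
\end{lemma}

\begin{proof}
We fix an embedding of $K$ and a point $z\in\Sigma$, and put $p=p_z(a)$, $q=p_z(b)$ and $v=\log w_z$. Up to holomorphic functions of $w_z$ that vanish at $z$, we have $\ell_a=pv+\alpha$ and $\ell_b=qv+\beta$, where $e^\alpha$ and $e^\beta$ represent $\kappa_z(a)$ and $\kappa_z(b)$. Integrating $dL_2=\ell_b\,d\ell_a$, we get
$$
L_2=\tfrac12pq\,v^2+p\beta v+\text{constant}+o(1)
$$
as $w_z\to0$ with $\im v$ bounded. Hence $v\mapsto v+2\pi i$ adds
$$
2\pi i\,(pqv+p\beta)+\tfrac12(2\pi i)^2pq+o(1)
$$
to $L_2$. By (ii), in which $\rho_1=2\pi iq$, it also adds $\rho_2+2\pi i\,q(pv+\alpha)+o(1)$. Comparing the two expressions, we find that $p\beta-q\alpha\in2\pi i\Q$, which is \eqref{tame}.
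\end{proof}

\begin{lemma}\label{lemnorm}
If $a$ lies in a tempered plane, then $|a|\ll|\dv a|$.
\end{lemma}

\begin{proof}
We fix a decomposition $\Q^n=E_0\oplus E_1$ with $E_0=\ker\dv$. For $a_0\in E_0$ the function $x^{a_0}$ is constant and equal to $\kappa_z(a_0)$ for all $z$. Moreover $h(x^{a_0})\gg|a_0|$, because $a_0\mapsto x^{a_0}$ is injective and the logarithmic embedding of a finitely generated subgroup of $K^*$ has finite kernel and discrete image.

Let $W$ be a tempered plane. If $b\in W\cap E_0$, then \eqref{tame}, applied with a vector of $W$ having non-zero order at some $z$, gives $x^b=1$. So $\dv$ is injective on $W$. Given $a\in W$, we can thus choose $b\in W$ such that $q=\dv b$ is non-zero and orthogonal to $p=\dv a$. Write $a=a_0+a_1$ and $b=b_0+b_1$ according to the decomposition, so that $|a_1|\ll|p|$ and $|b_1|\ll|q|$. We raise \eqref{tame} to the power $q_z$ and multiply over $z$. The exponent of $x^{b_0}$ is $\sum p_zq_z=0$, and we are left with
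$$
(x^{a_0})^{|q|^2}=\prod_{z\in\Sigma}\kappa_z(b_1)^{p_zq_z}\,\kappa_z(a_1)^{-q_z^2}.
$$
The right-hand side has height $\ll|p||q|^2$. Hence $|a_0|\ll|p|$.
\end{proof}

The following lemma is where we use that the same condition holds at all conjugates of $s$. For $k=2$, the function $R_2$ in its proof is essentially the volume function studied by Guilloux and March\'e \cite{GM}.

\begin{lemma}\label{lemrolle}
Let $s\in S_0$ and let $a,b$ be as in Lemma \ref{lemchain}. The number of conjugates of $s$ at which $\log|x^b|\neq0$ is $O(1)$.
\end{lemma}

\begin{proof}
All conjugates of $s$ satisfy $\log|x^a|=0$. The form $d\ell_a=\sum a_j\,dx_j/x_j$ is non-zero and has at most simple poles, all in $\Sigma$, so it has $O(1)$ zeros. It is thus enough to count the conjugates in
$$
Z=\{\xi\in S(\C):\ \log|x^a|(\xi)=0,\ \ \log|x^b|(\xi)\neq0,\ \ d\ell_a(\xi)\neq0\}.
$$
As $(a,b)$ varies in $\R^{2n}$, these sets form a definable family in the structure $\R_{\exp}$, which is o-minimal by Wilkie's theorem \cite{Wilkie}. So $Z$ has $O(1)$ connected components.

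Take one of them, and let $Z'$ be a connected component of its preimage in $\tS$. Then $Z'$ is a connected real curve that covers the chosen component. On $Z'$ we have $\ell_a=i\theta$, where $\theta$ is real and has no critical points, so $\theta$ identifies $Z'$ with an interval. Put $R_j=\im(i^{-j}L_j)$. By (i) we have $dR_j/d\theta=R_{j-1}$ on $Z'$, and hence
$$
\frac{d^{k-1}R_k}{d\theta^{k-1}}=R_1=-\log|x^b|\neq0 .
$$
By Rolle's theorem, $R_k$ has at most $k-1$ zeros on $Z'$. By (iii), it vanishes above every conjugate of $s$. Finally, $k$ is bounded because $\fu_k\neq0$.
\end{proof}

We now show that $\log|x^b|$ cannot vanish on the whole curve $\log|x^a|=0$. We need this for real exponents.

\begin{lemma}\label{lemmax}
Let $Y$ be a compact connected Riemann surface and $\Sigma\subset Y$ a finite set. Let $A,B$ be harmonic functions on $Y\setminus\Sigma$ such that, in a local coordinate $w_z$ at each $z\in\Sigma$,
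$$
A=p_z\log|w_z|+\alpha_z+o(1),\qquad B=q_z\log|w_z|+\beta_z+o(1),\qquad p_z\beta_z=q_z\alpha_z .
$$
If the vectors $(p_z)$ and $(q_z)$ are linearly independent, then there is a point of $Y\setminus\Sigma$ at which $A=0$ and $B\neq0$.
\end{lemma}

\begin{proof}
Suppose that $B$ vanishes wherever $A$ does. We extend $A$ and $B$ to continuous maps $Y\to[-\infty,\infty]$. If $z\in\Sigma$ and $A(z)=0$, then $A$ is harmonic at $z$, so its zeros accumulate at $z$ and $B(z)=0$. In particular, $p_z=0$ implies $q_z=0$, since otherwise $A(z)=\alpha_z=0$ while $B(z)=\pm\infty$.

By the maximum principle, some $p_z$ are positive and some are negative. Let $r$ be the maximum of $q_z/p_z$ over the $z$ with $p_z>0$, and suppose that it is attained at $z_0$. At each point of $\Sigma$ in the open set $\Omega=\{A<0\}$ we have $q_z-rp_z\leq0$. So $G=B-rA$ extends to a superharmonic function on $\Omega$. It tends to $0$ at the boundary of $\Omega$, hence $G\geq0$ on $\Omega$. But $z_0\in\Omega$ and $G(z_0)=\beta_{z_0}-r\alpha_{z_0}=0$. By the minimum principle $G$ vanishes near $z_0$, and then on all of $Y\setminus\Sigma$. This gives $q_z=rp_z$ for all $z$, a contradiction.
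\end{proof}

The last ingredient is a lower bound for the height. For a function $\varphi$ on $X(\C)$ and $s\in X(\Qbar)$, we write $\varphi[s]$ for the average of $\varphi$ over the conjugates of $s$. For a non-constant $F\in K(X)$, we let $\mu_F$ be the pull-back under $F$ of the Haar measure of the unit circle, normalized to be a probability measure on $X(\C)$. The following is the variational argument of \cite{SUZ,Yuan}. We include it because we need a constant that does not depend on $F$.

\begin{proposition}\label{propYuan}
Let $\varphi$ be a smooth real function on $X(\C)$, invariant under complex conjugation. There is $c(\varphi)>0$ such that, for every non-constant $F\in K(X)$, every rational $t>0$ and every sequence of distinct points $s_\nu\in X(\Qbar)$,
$$
\liminf_{\nu\to\infty}\Big(\frac{h(F(s_\nu))}{\deg F}+t\,\varphi[s_\nu]\Big)\geq t\int\varphi\,d\mu_F-c(\varphi)\,t^2 .
$$
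\end{proposition}

\begin{proof}
We divide arithmetic intersection numbers by $[K:\Q]$. Yuan's inequality \cite[Theorem 2.2]{Yuan}, combined with Minkowski's theorem as in \cite[Section 3]{Yuan}, states that if $\ol{A},\ol{B}$ are nef adelic $\Q$-line bundles on $X$ with $\deg A>\deg B>0$, then
$$
\liminf_{\nu\to\infty}h_{\ol{A}-\ol{B}}(s_\nu)\geq\frac{\ol{A}^2-2\,\ol{A}\cdot\ol{B}}{2\deg(A-B)} .
$$
Let $\ol{L}$ be $1/\deg F$ times the pull-back under $F$ of $\cO(1)$ with its canonical metric. It is nef of degree one, $\ol{L}^2=0$, and its height is $h\circ F/\deg F$. We write the trivial bundle with metric $\|1\|=e^{-\varphi}$ as a difference $\ol{M}_1-\ol{M}_2$ of two arithmetically ample line bundles that depend only on $\varphi$. For $\ol{A}=\ol{L}+t\ol{M}_1$ and $\ol{B}=t\ol{M}_2$ we find
$$
\ol{A}^2-2\,\ol{A}\cdot\ol{B}=2t\int\varphi\,d\mu_F+t^2\big(\ol{M}_1^2-2\,\ol{M}_1\cdot\ol{M}_2\big),
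$$
and the claim follows.
\end{proof}

We can now conclude. The bound for the height below follows \cite{BMZ}. The use of real exponents together with equidistribution is in the spirit of DeMarco and Mavraki \cite{DM}.

Suppose that $S_0$ contains a sequence of distinct points $s_\nu$, and let $a_\nu,b_\nu$ be given by Lemma \ref{lemchain}. By Lemma \ref{lemtame} they span a tempered plane. We add a rational multiple of $a_\nu$ to $b_\nu$ to make $\dv b_\nu$ orthogonal to $\dv a_\nu$, and then rescale by rational numbers so that $1\leq|a_\nu|,|b_\nu|\leq2$. This preserves the relation $x^{a_\nu}(s_\nu)=1$ and the conclusion of Lemma \ref{lemrolle}. After passing to a subsequence, $a_\nu\to a$ and $b_\nu\to b$ in $\R^n$. By Lemma \ref{lemnorm}, the orthogonal vectors $\dv a$ and $\dv b$ are both non-zero.

Let $h_X\geq1$ be a Weil height on $X$ attached to a divisor of degree one. Put $\delta(a')=\frac12\sum_z|p_z(a')|$, which is the degree of $x^{a'}$ when $a'$ has integer entries. For all $a'\in\Q^n$ we have
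\begin{equation}\label{upper}
h(x^{a'}(s_\nu))=h(x^{a'-a_\nu}(s_\nu))\ll|a'-a_\nu|\,h_X(s_\nu).
\end{equation}
For fixed $a'$, the quotient $h(x^{a'}(s))/h_X(s)$ tends to $\delta(a')$ as $h_X(s)\to\infty$. If $h_X(s_\nu)$ were unbounded, we would get $\delta(a')\ll|a'-a|$ for all $a'\in\Q^n$, which is absurd as $\delta(a)>0$. So $h_X(s_\nu)\leq T$ for some $T$, and $[K(s_\nu):\Q]\to\infty$ by Northcott's theorem.

We take logarithms of absolute values in \eqref{tame} for $a_\nu,b_\nu$ and pass to the limit. This shows that $\log|x^a|$ and $\log|x^b|$ satisfy the hypotheses of Lemma \ref{lemmax} on each component of $X(\C)$. Hence there is $\xi\in S(\C)$ with $\log|x^a|(\xi)=0$ and $\log|x^b|(\xi)\neq0$. We choose a smooth function $\varphi\geq0$, invariant under complex conjugation, with $\varphi(\xi)>0$ and with compact support in the subset of $S(\C)$ where $\log|x^b|\neq0$. For large $\nu$, the function $\log|x^{b_\nu}|$ has no zero on this support. So Lemma \ref{lemrolle} gives $\varphi[s_\nu]\to0$.

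For $a'\in\R^n$ with $\dv a'\neq0$, consider the positive measure
$$
\mu_{a'}=\frac{dd^c\max\{0,\log|x^{a'}|\}}{[K:\Q]\,\delta(a')}
$$
on $S(\C)$, where $dd^c\log|w|$ is the unit mass at $w=0$. Integration by parts shows that $\int\varphi\,d\mu_{a'}$ is continuous in $a'$. The non-constant harmonic function $\log|x^a|$ vanishes at $\xi$, so its positive part is not harmonic in any neighbourhood of $\xi$. Thus $\xi$ lies in the support of $\mu_a$, and $\int\varphi\,d\mu_a=3\eta$ for some $\eta>0$.

Fix a rational $t>0$ with $c(\varphi)t\leq\eta$. Let $a'\in\Q^n$ be so close to $a$ that $\dv a'\neq0$ and $\int\varphi\,d\mu_{a'}\geq2\eta$. Let $m$ be a common denominator of the entries of $a'$ and put $F=\prod x_j^{ma'_j}$. Then $\deg F=m\delta(a')$ and $\mu_F=\mu_{a'}$, so Proposition \ref{propYuan} gives
$$
\liminf_{\nu\to\infty}h(x^{a'}(s_\nu))\geq t\eta\,\delta(a').
$$
Together with \eqref{upper}, this yields $t\eta\,\delta(a')\ll T|a'-a|$. Letting $a'\to a$, we get $\delta(a)=0$, a contradiction. Hence $S_0$ is finite, and Theorem \ref{mainthm} is proved.

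\section{Proof of Theorem \ref{motthm} and its corollaries}\label{secmot}

We begin by recalling the dictionary between period matrices and Galois groups; see \cite{BD,DG}. Let $\Gamma_N\subset N(\C)$ be the group $\Gamma$ attached to $\fn$, and let $\tau$ act by $(2\pi i)^j$ in degree $j$. An element $P\in N(\C)$ defines a mixed Tate Hodge structure on $V\otimes\C$, whose two filtrations come from the grading and whose rational structure is $P\tau V$. Every mixed Tate Hodge structure with graded space $V$ arises from a unique coset $P\Gamma_N$. We view its Mumford--Tate group inside $\mathrm{GL}(V)$ through the graded fibre functor, and write $\mathfrak{m}(P)\subseteq\fn$ for the Lie algebra of the unipotent radical.

\begin{lemma}\label{lemdict}
\begin{enumerate}[\rm(a)]
\item For a graded Lie subalgebra $\fh\subseteq\fn$, we have $P\in H(\C)\Gamma_N$ if and only if $\mathfrak{m}(P)\subseteq\fh$.
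\item In a family of mixed Tate motives, $\fu(s)$ is generated by the algebras $\mathfrak{m}(P)$ at the conjugates of $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $P\in H(\C)$, the above construction applies to every representation of $H\rtimes\Gm$. It gives a tensor functor to mixed Tate Hodge structures that respects the graded fibre functor, so $\mathfrak{m}(P)\subseteq\fh$. Conversely, on the Tannakian category generated by our Hodge structure, the splittings of the weight filtration that are functorial and compatible with tensor products form a torsor under $\exp\mathfrak{m}(P)$. This torsor has a rational point because the group is unipotent, and the Hodge filtration provides a complex point. Their ratio lies in $\exp(\mathfrak{m}(P)\otimes\C)$ and represents the coset $P\Gamma_N$.

(b) The Hodge realizations are tensor functors, so $\fu(s)$ contains these algebras. If they generated a proper subalgebra, they would all be killed by a character of $\fu(s)$, of degree $k$ say. This character defines a non-trivial extension of $\Q(0)$ by $\Q(k)$ over $K(s)$ that splits in every Hodge realization. But the group of such extensions is $K_{2k-1}(K(s))\otimes\Q$, and the regulators of all the embeddings $K(s)\to\C$ are jointly injective on it. This is clear for $k=1$ and is Borel's theorem for $k\geq2$; see \cite[1.6 and Proposition 2.14]{DG}.
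\end{proof}

\begin{proof}[Proof of Theorem \ref{motthm}]
Let $\fu$ be the Lie algebra generated by the $\mathfrak{m}(P(\xi))$ for all $\xi\in\tS$. By Lemma \ref{lemdict}, it is the smallest graded subalgebra with $P(\tS)\subseteq U(\C)\Gamma_N$, and it contains every $\fu(s)$. The group $\Gamma_N$ is countable, so by Baire's theorem and analytic continuation each component of $\tS$ is mapped into a single coset $U(\C)\gamma$ with $\gamma\in\Gamma_N$. After replacing $P$ by $P\gamma^{-1}$ there, $P$ takes values in $U(\C)$. Then $u\in\fu_1\otimes\cO(S)^*$ and the monodromy lies in $\Gamma_N\cap U(\C)=\Gamma$. We have thus obtained a generic $U$-variation, and $\fu$ is the generic Lie algebra of the family.

For $\fh\subseteq\fu$ we have $H(\C)\Gamma_N\cap U(\C)=H(\C)\Gamma$, so Lemma \ref{lemdict} shows that $s\in S_{\fu(s)}$ for all $s$. By Theorem \ref{mainthm}, $\fu(s)$ has codimension at most one in $\fu$ for all but finitely many $s$. If the codimension is one, then $\fu(s)$ is the kernel of a character, which has degree one by Lemma \ref{lemchar}. Therefore $\fu(s)_k=\fu_k$ for $k\geq2$.
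\end{proof}

\begin{proof}[Proof of Corollary \ref{corint}]
For each tuple $y=y^{(j)}(s)$, consider the motivic torsor of paths from $y_0$ to $y_{k+1}$ on $\mathbb{A}^1\setminus\{y_1,\dots,y_k\}$, truncated at length $k$, with the standard tangential base points where needed \cite{DG,Gon05}. Let $M_s$ be the direct sum of these $r$ motives. Their Hodge realizations form a variation whose connection is given by the logarithmic differentials of the non-zero differences of entries \cite{Gon01}. So the $M_s$ form a family of mixed Tate motives.

By definition, $I(y^{(j)}(s))$ is a matrix coefficient of $M_s$. In other words, there is a linear form $\lambda_j$ on $\fn_k$, independent of $s$, such that $I(y^{(j)}(s))$ is the pull-back of $\lambda_j$ under the surjection from the motivic Lie algebra onto $\fu(s)$. (By Lemma \ref{lemdict}, $\fu(s)$ does not change when $K(s)$ is enlarged.) Thus $\sum n_jI(y^{(j)}(s))=0$ if and only if $\sum n_j\lambda_j$ vanishes on $\fu(s)_k$. For all but finitely many $s$, Theorem \ref{motthm} gives $\fu(s)_k=\fu_k$, and this space contains $\fu(s')_k$ for every $s'\in S(\Qbar)$.
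\end{proof}

\begin{proof}[Proof of Corollary \ref{corladder}]
We apply Corollary \ref{corint} to $\Li_k^{\cL}(y),\dots,\Li_k^{\cL}(y^J)$ and $\zeta^{\cL}(k)$, taking for $S$ the complement in $\Gm$ of the roots of unity of order at most $J$. It then suffices to show that no relation as in the statement holds for all integers $y\geq2$ with the same coefficients.

The cobracket of $\cL$ kills $\zeta^{\cL}(k)$ and, up to a sign, sends $\Li^{\cL}_k(y)$ to $\Li^{\cL}_{k-1}(y)\wedge y$. Here $\cL_1=\Qbar^*\otimes\Q$ and $\Li_1^{\cL}(y)=(1-y)^{-1}$; see \cite{BD,Gon05}. Applying the cobracket $k-1$ times to such a relation, we find that
$$
\Phi(y)=\prod_{j=1}^J(1-y^j)^{j^{k-1}n_j}
$$
satisfies $\Phi(y)\wedge y=0$. Since $y$ is coprime to each $1-y^j$, this forces $\Phi(y)=\pm1$ for all integers $y\geq2$. So the rational function $\Phi$ is constant. But if $j$ is the largest index with $n_j\neq0$, then $\Phi$ has a zero or a pole at the primitive $j$-th roots of unity. This contradiction ends the proof.
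\end{proof}

\end{document}
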